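\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Osc}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\Ev}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\title{Localized quasi-periodic solutions of nonlinear Klein--Gordon equations with decaying potentials}
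\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct real, spatially localized, time-quasi-periodic solutions with any number of frequencies for nonlinear Klein--Gordon equations on $\R^d$, $d\geq 1$, with a smooth potential vanishing at infinity. We begin with a compactly supported radial potential having $n\geq 2$ radial bound states and a regular threshold. For almost every mass, a small superposition of these bound states continues to an exact quasi-periodic solution of Schwartz class, once a suitable small tail is added to the potential. The tail is supported far from the origin and decays like $|x|^{-1}$ up to a power of $\log|x|$. This contrasts with the radiation damping that generically destroys such superpositions for short-range potentials. The tail is a concatenation of oscillatory shells, which reflect a dense set of radiated frequencies. The small divisors are removed by coupling the nearly resonant harmonics to free standing waves, so that no KAM iteration is needed. In particular, the focusing and defocusing cubic equations have finite-energy invariant tori of every dimension $n\geq2$ for suitable arbitrarily small potentials.
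\end{abstract}

\section{Introduction}\label{sec:intro}

Let $d\in\N$ and $m>0$. We study spatially localized oscillations in the nonlinear Klein--Gordon equation
\begin{align}\label{e:KG}
\partial_t^2u-\Delta u+\big(m^2+V(x)\big)u+f(u)=0,\qquad u(t,x)\in\R,\ t\in\R,\ x\in\R^d,
\end{align}
where the potential $V$ is smooth and tends to $0$ as $|x|\to\infty$. Throughout, $f$ is odd and real analytic near $0$, with $f(u)=\lambda u^3+O(u^5)$ and $\lambda\neq0$.

Equation~\eqref{e:KG} describes waves in a nonlinear medium with an impurity. If $-\Delta+V$ has $n$ bound states, then their superpositions solve the linearized equation. They are localized in space and quasi-periodic in time. On bounded intervals, KAM theory shows that many such motions survive the nonlinearity~\cite{Kuksin,Wayne}. On $\R^d$ there is a strong obstruction. The nonlinearity generates integer combinations of the basic frequencies, and for $n\geq2$ these are typically dense in the continuous spectrum. Each of them opens a channel through which energy can escape to infinity.

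This raises the question whether an equation of the form~\eqref{e:KG} can have a finite-energy solution that is quasi-periodic but not periodic. The integrable sine-Gordon equation, with $d=1$ and $V=0$, has such solutions, namely bound states of several breathers~\cite{AKNS}. To our knowledge, no other example was known. For non-integrable wave equations on the whole space, the available constructions of localized oscillations concern a \emph{single} frequency. They yield either breathers in media that are asymptotically periodic rather than homogeneous~\cite{Blank,HOR}, or time-periodic solutions with standing-wave tails~\cite{Lu,Scheider}. Localized quasi-periodic solutions are known on lattices in which linear waves do not propagate~\cite{BourgainWang,FLS}. We refer to~\cite[Remark~1.1]{FLS} for a discussion of this contrast with hyperbolic equations.

We answer the question affirmatively, in every dimension, for every number of frequencies and for every nonlinearity $f$ as above.

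\subsection{The case of short-range potentials}

For rapidly decaying $V$, the known results point to nonexistence. Sigal~\cite{Sigal} proved that periodic and quasi-periodic solutions of the linear equation do not continue under generic nonlinear perturbations. His genericity condition is called the nonlinear Fermi golden rule. Soffer and Weinstein~\cite{SW} considered $d=3$, a cubic nonlinearity and one bound state whose third harmonic lies in the continuous spectrum. Under the Fermi golden rule they showed that small localized data decay, which excludes small quasi-periodic solutions. Bambusi and Cuccagna~\cite{BC} treated any number of bound states and all data of small energy, again under a genericity assumption. The resulting energy transfer was quantified in~\cite{LLY}. See~\cite{CDKP,LP} for other nonlinearities and for the one-dimensional case. In~\cite{BC,SW} the potential decays faster than $|x|^{-5}$.

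\subsection{Main results}

We show that radiation damping can be switched off completely by a small change of the potential far away from the impurity. In dimension one, ``radial'' means ``even''.

\begin{Theorem}[Informal existence result]\label{t:informal}
Let $V_0\in C_c^\infty(\R^d)$ be radial. Suppose that, on radial functions, $-\Delta+V_0$ has exactly $n\geq2$ negative eigenvalues $-\mu_1^2<\ldots<-\mu_n^2$, with eigenfunctions $\varphi_1,\ldots,\varphi_n$, and that $0$ is neither an eigenvalue nor a resonance. Then the following holds for almost every $m>\mu_1$, all $a_1,\ldots,a_n\in\R\setminus\{0\}$ and all sufficiently small $\eps>0$.

There is a smooth radial function $W$, which vanishes for $|x|\leq\eps^{-c}$ and obeys
\begin{align*}
|W(x)|\leq C\,\frac{(\log|x|)^{16(n+2)}}{|x|},
\end{align*}
such that~\eqref{e:KG} with $V=V_0+W$ has a quasi-periodic solution
\begin{align*}
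u(t,x)=2\eps\sum_{i=1}^na_i\varphi_i(x)\cos(\omega_it)+O\big(\eps^{5/4}\big),\qquad \omega_i=\sqrt{m^2-\mu_i^2}+O(\eps^2).
\end{align*}
The solution is a Schwartz function of $x$, and its orbit is dense in an $n$-dimensional torus in the energy space. The constants $c,C>0$ do not depend on $\eps$.
\end{Theorem}

The precise statements are Theorem~\ref{t:main} and Proposition~\ref{p:generic}. The tail $W$ is square integrable in $|x|$. By the theorem of Deift and Killip~\cite{DK}, the absolutely continuous spectrum of $-\Delta+V+m^2$ is therefore still $[m^2,\infty)$. Thus, the solutions do not rely on spectral gaps. We also show in Proposition~\ref{p:sharp} that, under the Fermi golden rule, Theorem~\ref{t:main} becomes false if the logarithmic factor is deleted.

The proof has to overcome two obstacles. The first is radiation. Each harmonic $k\in\Z^n$ with $k\cdot\omega>m$ carries a standing-wave tail. We make all these tails decay by concatenating spherical shells in which $W$ oscillates at twice the wave numbers of more and more harmonics. This resonance mechanism is due to von Neumann and Wigner~\cite{vNW}. Naboko~\cite{Naboko} and Simon~\cite{Simon} used it to embed dense sets of eigenvalues in the continuous spectrum of linear operators. Treating finitely many frequencies on each of a sequence of intervals, by means of Pr\"ufer variables, is also known from the linear theory, see for instance~\cite{JL}. In the linear problem one may postpone a given frequency for as long as one likes. Here this is impossible, because a shell can amplify the harmonics that it does not treat, and the nonlinearity feeds this growth back into all the others. We handle this with weights that first increase and then decrease along the shells, and that improve under cubic products.

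The second obstacle is small divisors. Infinitely many of the numbers $k\cdot\omega$ come arbitrarily close to a bound-state frequency. For these harmonics we invert the linear operator only on the complement of the bound state, which leaves infinitely many solvability conditions. To meet them, we add an auxiliary standing wave of amplitude $\eps^{3/2}$. It couples each nearly resonant harmonic to its own radiating harmonic, whose amplitude is free. Using the amplitude of a tail to meet a solvability condition is familiar from Beale's construction of generalized solitary waves~\cite{Beale}. Here infinitely many amplitudes act through the nonlinearity, and the resulting system is diagonal to leading order. The solution and the potential are then obtained together from the Schauder--Tychonoff theorem.

\begin{Remark}
The tail $W$ depends on $\eps$, $a$ and $f$, and it is of long range. So there is no conflict with~\cite{BC,Sigal,SW}. We do not decide whether quasi-periodic solutions exist for exceptional short-range potentials, and we make no claim about stability.
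\end{Remark}

\subsection{Application to model equations}

Our results cover the focusing and defocusing cubic equations, $f(u)=\mp u^3$, and the sine-Gordon equation with a potential, $f(u)=m^2(\sin u-u)$. For each of them, and for any prescribed $d\geq1$, $m>0$ and $n\geq2$, we obtain arbitrarily small decaying potentials that support a localized solution with exactly $n$ independent frequencies. More generally, potentials that support localized quasi-periodic solutions are uniformly dense among all radial potentials that vanish at infinity and make $-\Delta+V+m^2$ strictly positive.

\paragraph*{Outline of paper.} In~\S\ref{sec:setup} we state the hypotheses and introduce the weights and the class of potentials. The existence theorem is proved in~\S\ref{sec:existence}. The logarithmic factor is discussed in~\S\ref{sec:sharp}. In~\S\ref{sec:applications} we verify the hypotheses for almost every mass and treat the model equations. Appendices~\ref{app:averaging} and~\ref{app:diophantine} contain an averaging lemma and a lemma on Diophantine vectors.

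\section{Notation and set-up}\label{sec:setup}

We identify radial functions on $\R^d$ with functions of $r=|x|$, and write $\langle g_1,g_2\rangle=\int_{\R^d}g_1g_2\,\de x$. A solution $v$ of a radial differential equation is called \emph{regular} if $v\in C^2([0,\infty))$ and $v'(0)=0$. For $k\in\Z^n$ we put $|k|=|k_1|+\ldots+|k_n|$, and $\eb_1,\ldots,\eb_n$ are the unit vectors. The letters $c,C$ denote positive constants that are independent of the quantities $\eps$, $R$, $\omega$, $k$, $j$ and $\zeta$ introduced below.

\subsection{The trapping potential}

Let $V_0\in C_c^\infty(\R^d)$ be real and radial. Equation~\eqref{e:KG} is invariant under the scaling
\begin{align}\label{e:scaling}
\big(u(t,x),V(x),m,f\big)\mapsto\big(u(st,sx),s^2V(sx),sm,s^2f\big),\qquad s>0.
\end{align}
Hence we may assume that $V_0$ is supported in $\{r<1\}$. Let $L_0=-\Delta+V_0+m^2$, acting on radial functions. Denote by $\psi_\nu$ the regular solution of $L_0\psi=\nu^2\psi$ with $\psi(0)=1$. Our hypotheses are as follows.
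\begin{itemize}
\item[\textbf{(H1)}] The spectrum of $L_0$ below $m^2$ consists of $n\geq2$ eigenvalues $\Omega_i^2$, where $0<\Omega_1<\ldots<\Omega_n<m$. We denote the real normalized eigenfunctions by $\varphi_i$.
\item[\textbf{(H2)}] The threshold is regular: on $r\geq1$, the function $\psi_m$ is not a multiple of $\min\{1,r^{2-d}\}$.
\item[\textbf{(H3)}] There are $\gamma,\tau_0>0$ with $|k\cdot\Omega+lm|\geq\gamma|k|^{-\tau_0}$ for all $k\in\Z^n\setminus\{0\}$ and $l\in\{0,\pm1\}$.
\item[\textbf{(H4)}] There is $\nu>m$ with $B_i(\nu,\nu+2\Omega_i)\neq0$ for $i=1,\ldots,n$, where $B_i(\nu,\nu')=\langle\varphi_i^2,\psi_\nu\psi_{\nu'}\rangle$.
\end{itemize}
For $r\geq1$ the functions $\varphi_i$ and $\psi_\nu$ are given by Bessel functions. So $\varphi_i$ decays exponentially, and $\psi_\nu$ is bounded uniformly for $\nu$ in compact subsets of $(m,\infty)$. Moreover, $\psi_\nu(r)$ is entire in $\nu$, and its exponential growth rate in $r$ is at most $|\Im\sqrt{\nu^2-m^2}|$. It follows that $B_i$ is real analytic on $(m,\infty)^2$.

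\subsection{Formulation of the existence problem}

The function $u(t,x)=U(\omega t,x)$, with $U\colon\T^n\times\R^d\to\R$, solves~\eqref{e:KG} for $V=V_0+W$ if
\begin{align}\label{e:torus}
(\omega\cdot\partial_\theta)^2U+(L_0+W)U+f(U)=0.
\end{align}
Let $\Lambda=\{k\in\Z^n:|k|\text{ is odd}\}$. We work with Fourier series
\begin{align*}
U(\theta,x)=\sum_{k\in\Lambda}U_k(r)\eu^{\iu k\cdot\theta},\qquad U_{-k}=U_k\in C([0,\infty),\R).
\end{align*}
This form is preserved by products of an odd number of factors. Fix $a_1,\ldots,a_n\in\R\setminus\{0\}$ and set
\begin{align*}
\Phi(\theta,r)=2\sum_{i=1}^na_i\varphi_i(r)\cos\theta_i.
\end{align*}

Put $\tau=n+5(\tau_0+1)$. We call $\omega\in\R^n$ \emph{admissible} if $|\omega-\Omega|\leq1$ and
\begin{align}\label{e:dioph}
|k\cdot\omega+lm|\geq\tfrac12\gamma|k|^{-\tau},\qquad k\in\Z^n\setminus\{0\},\ l\in\{0,\pm1\}.
\end{align}
For admissible $\omega$ we write $\nu_k=k\cdot\omega$ and $\Lambda_+=\{k\in\Lambda:\nu_k>0\}$. Let $\delta>0$ be such that the intervals $[\Omega_i-\delta,\Omega_i+\delta]$ are disjoint and lie in $(0,m)$. We will fix $\delta$ in~\S\ref{sec:existence}, independently of $\eps$. We split $\Lambda_+$ into the \emph{radiating}, \emph{singular} and \emph{evanescent} harmonics
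\begin{align*}
\Osc=\{k\in\Lambda_+:\nu_k>m\},\qquad \Sing=\bigcup_{i=1}^n\Sing_i,\qquad \Ev=\Lambda_+\setminus(\Osc\cup\Sing),
\end{align*}
where $\Sing_i=\{k\in\Lambda_+:|\nu_k-\Omega_i|<\delta\}$. The wave number of $k\in\Osc$ is $\kappa_k=(\nu_k^2-m^2)^{1/2}$.

\subsection{Shells and weighted norms}

Let $R$ be a large parameter and define
\begin{align*}
\ell_j=c_0R\,\eu^{\sqrt j},\qquad r_1=R,\qquad r_{j+1}=r_j+\ell_j,\qquad j\geq1.
\end{align*}
The ratio $\ell_j/r_j$ is at most $c_0\eu^{\sqrt j}$. It is also at most $\eu^{\sqrt j}/\sum_{j'=1}^{j-1}\eu^{\sqrt{j'}}$, which tends to $0$ as $j\to\infty$. So we can fix $c_0\in(0,1]$, independently of $R$, such that
\begin{align}\label{e:thin}
(d-1)\ell_j\leq\eta_0r_j,\qquad j\geq1,
\end{align}
where $\eta_0$ is the constant from Lemma~\ref{l:averaging}. Let $I_0=[0,R)$ and $I_j=[r_j,r_{j+1})$, and define $j(r)$ by $r\in I_{j(r)}$. For large $R$ we have
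\begin{align}\label{e:shell1}
|j(r)-j(s)|\leq1+\frac{|r-s|}{c_0R},\qquad r_{j+1}\leq R\big(1+j\eu^{\sqrt j}\big)\leq R\,\eu^{2\sqrt j}
\end{align}
for $r,s\geq0$ and $j\geq0$. If $r\in I_j$ with $j\geq1$, then also
\begin{align}\label{e:shell2}
r\leq Cj\ell_j,\qquad \tfrac14\log^2(r/R)\leq j\leq1+\log^2r.
\end{align}

With $b_k=(1+|k|)^{-n-1}\eu^{-|k|}$ and $N_k=|k|^{1/8}$, we introduce the weights
\begin{align*}
X_{k,j}=b_k\exp\big(-\max\{N_k-9j,\,7j\}\big),\qquad Y_{k,j}=b_k\exp\big(-\max\{N_k,\,7j\}-j\big).
\end{align*}
We abbreviate $X_k(r)=X_{k,j(r)}$ and $Y_k(r)=Y_{k,j(r)}$, and set
\begin{align*}
\|U\|_X=\sup_{k,r}\frac{|U_k(r)|}{X_k(r)},\qquad\|U\|_Y=\sup_{k,r}\frac{|U_k(r)|}{Y_k(r)},\qquad\|U\|_0=\sup_k\sup_{r\in I_0}\frac{|U_k(r)|}{X_{k,0}}.
\end{align*}
Solutions are measured in $\|\cdot\|_X$ and inhomogeneities in $\|\cdot\|_Y$. The definitions give
\begin{align}\label{e:weights}
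Y_{k,j}\leq\eu^{-j}X_{k,j},\qquad Y_{k,j}\leq Y_{k,0}=X_{k,0},\qquad\eu^{-7}X_{k,j}\leq X_{k,j+1}\leq\eu^9X_{k,j}.
\end{align}
For fixed $q\in\Z^n$, the ratio $X_{k+q,0}/X_{k,0}$ is bounded above and below. By~\eqref{e:shell1} and~\eqref{e:weights}, the weights vary slowly:
\begin{align}\label{e:slow}
X_k(s)\leq C\eu^{C|r-s|/R}X_k(r).
\end{align}

\begin{Lemma}\label{l:product}
We have $\|U_1U_2U_3\|_Y\leq C\|U_1\|_X\|U_2\|_X\|U_3\|_X$. The same inequality holds with all four norms replaced by $\|\cdot\|_0$. In particular, $\|f(U)\|_Y\leq C\|U\|_X^3$ if $\|U\|_X$ is small.
\end{Lemma}
\begin{proof}
Let $k=q_1+q_2+q_3$, where $|q_1|\geq|q_2|,|q_3|$. By concavity, $N_k\leq N_{q_1}+\frac18(N_{q_2}+N_{q_3})$. Fix $j\geq0$ and put $E_q=\max\{N_q-9j,7j\}$. Then
\begin{align*}
E_q\geq\tfrac18(N_q-9j)+\tfrac78\cdot7j=\tfrac18N_q+5j.
\end{align*}
We use this for $q_2$ and $q_3$, together with $E_{q_1}\geq N_{q_1}-9j$, and find $E_{q_1}+E_{q_2}+E_{q_3}\geq N_k+j$. The sum is also at least $21j$. Hence it is at least $\max\{N_k,7j\}+j$. Since $\sum_{q_1+q_2+q_3=k}b_{q_1}b_{q_2}b_{q_3}\leq Cb_k$, we obtain
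\begin{align*}
\sum_{q_1+q_2+q_3=k}X_{q_1,j}X_{q_2,j}X_{q_3,j}\leq CY_{k,j}.
\end{align*}
This proves both product estimates. The bound on $f(U)$ follows from the power series of $f$ and the inequality $\|\cdot\|_X\leq\|\cdot\|_Y$.
\end{proof}

\subsection{Oscillatory potentials}

Fix $g\in C_c^\infty((0,1))$ with $g\geq0$ and $\int g=8$. The shell $I_j$ will act on the finite set of harmonics
\begin{align*}
\Osc_j=\{k\in\Osc:|k|\leq K_j\},\qquad K_j=\big(16(j+1)\big)^8.
\end{align*}
Let $Z$ be the set of all families $\zeta=(\zeta_{j,k})_{j\geq1,\,k\in\Osc_j}$ of complex numbers with $|\zeta_{j,k}|\leq1$. It is convex, and compact in the product topology. For $\zeta\in Z$ we define a smooth function $w$ by $w=0$ on $I_0$ and
\begin{align*}
w(r)=\frac2{\ell_j}\,g\Big(\frac{r-r_j}{\ell_j}\Big)\sum_{k\in\Osc_j}\Re\big(\zeta_{j,k}\eu^{-2\iu\kappa_k(r-r_j)}\big),\qquad r\in I_j,\ j\geq1.
\end{align*}
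The associated potential is
\begin{align}\label{e:W}
W_\zeta=\frac{\Delta h}{h}=w'+w^2+\frac{d-1}rw,\qquad h(r)=\exp\Big(\int_0^rw(s)\,\de s\Big).
\end{align}
This factorized form is what makes our estimates uniform near the threshold $\nu_k=m$.

Note that $\kappa_k\geq\nu_k-m$ and $|\kappa_k-\kappa_{k'}|\geq|\nu_k-\nu_{k'}|$. By~\eqref{e:dioph}, the wave numbers $\kappa_k$, $k\in\Osc_j$, and their mutual distances are therefore at least $\sigma_j=\frac12\gamma(2K_j)^{-\tau}$. Their number $J_j$ is at most $CK_j^n$. Since $\ell_j/R$ grows faster than any power of $j$, we obtain
\begin{align}\label{e:separation}
\sum_{j\geq1}\frac{(1+J_j)^2}{\sigma_j\ell_j}\leq\frac CR.
\end{align}

\begin{Lemma}\label{l:potential}
For large $R$, admissible $\omega$ and $\zeta\in Z$, we have $\|\log h\|_{L^\infty}+\|W_\zeta\|_{L^\infty}\leq C/R$ and
\begin{align}\label{e:Wbound}
|\partial_r^\alpha W_\zeta(r)|\leq C_\alpha\frac{(\log r)^{16(n+\alpha+2)}}r,\qquad r\geq R,\ \alpha\in\N_0.
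\end{align}
\end{Lemma}
\begin{proof}
Integration by parts gives $|\int_{r_j}^rw|\leq CJ_j/(\sigma_j\ell_j)$ for $r\in I_j$. So the bound on $\log h$ follows from~\eqref{e:separation}. On $I_j$ we have $|\partial_r^\alpha w|\leq C_\alpha K_j^{n+\alpha}/\ell_j$. As $K_j^n/\ell_j$ is bounded, this yields $|\partial_r^\alpha W_\zeta|\leq C_\alpha K_j^{n+\alpha+1}/\ell_j$. The remaining claims follow from the definition of $\ell_j$ and from~\eqref{e:shell2}.
\end{proof}

\section{Existence of localized quasi-periodic solutions}\label{sec:existence}

We now state our main theorem. We write $\log_+s=\max\{\log s,0\}$.

\begin{Theorem}\label{t:main}
Assume {\upshape(H1)--(H4)} and let $a_1,\ldots,a_n\in\R\setminus\{0\}$. There are $C,\eps_0>0$ such that the following holds for each $\eps\in(0,\eps_0)$, with $R=\eps^{-1/(4d+8)}$. There exist $\omega\in\R^n$, a radial potential $W\in C^\infty(\R^d)$ and a real solution $U\in C^\infty(\T^n\times\R^d)$ of~\eqref{e:torus}, radial in $x$, with these properties.
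\begin{itemize}
\item[1.] The vector $\omega$ satisfies~\eqref{e:dioph} and $|\omega-\Omega|\leq C\eps^2$.
\item[2.] The potential $W$ vanishes for $r\leq R$ and obeys~\eqref{e:Wbound}, with constants independent of $\eps$.
\item[3.] The function $U$ is holomorphic in $\theta$ on the strip $\max_i|\Im\theta_i|<1$, where it satisfies
\begin{align}\label{e:Ubound}
|U(\theta,r)-\eps\Phi(\theta,r)|\leq C\eps^{5/4}\exp\big(-\log_+^2(r/R)\big).
\end{align}
\item[4.] All derivatives of $U$ decay faster than any power of $r$, and $\theta\mapsto(U,\omega\cdot\partial_\theta U)(\theta,\cdot)$ is an embedding of $\T^n$ into $H^1(\R^d)\times L^2(\R^d)$.
\end{itemize}
\end{Theorem}

The proof rests on two lemmas about the linear equations
\begin{align}\label{e:linear}
(L_0+W_\zeta-\nu_k^2)v_k=F_k,\qquad k\in\Lambda_+.
\end{align}
For radiating harmonics, we solve~\eqref{e:linear} as an initial value problem in $r$ and choose $\zeta$ so that all solutions decay. For the other harmonics, we solve a boundary value problem, with bounds that are uniform in $\zeta$.

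Below, continuity always refers to the product topology. That is, we use locally uniform convergence of each function $F_k$ or $v_k$ and convergence of each scalar component.

\begin{Lemma}\label{l:radiating}
Let $R$ be large, $\omega$ admissible and $\varrho>0$. Let $\|F\|_Y\leq\varrho$, and let $v^0_k\in\R$ satisfy $|v_k^0|\leq\varrho X_{k,0}$ for $k\in\Osc$. Then there exists $\zeta\in Z$ such that, for all $k\in\Osc$, the regular solution of~\eqref{e:linear} with $v_k(0)=v_k^0$ obeys
\begin{align}
|v_k(r)|&\leq CR^2\varrho X_k(r),&&r\geq0,\label{e:rad1}\\
|v_k(r)-v_k^0\psi_{\nu_k}(r)|&\leq CR^2\|F\|_YX_{k,0},&&r\in I_0.\label{e:rad2}
\end{align}
For fixed $\varrho$, both $\zeta$ and $(v_k)_{k\in\Osc}$ depend continuously on $(F,v^0)$.
\end{Lemma}
\begin{proof}
Let $k\in\Osc$ and $\kappa=\kappa_k$. On the shell $I_j$, $j\geq1$, we use the vector $\xi=(v_k,p)$, with $p=v_k'-wv_k$, and the norm
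\begin{align*}
|\xi|_j=\big(v_k^2+p^2/\tilde\kappa_j^2\big)^{1/2},\qquad\tilde\kappa_j=\max\{\kappa,1/\ell_j\}.
\end{align*}
We have $|\cdot|_{j+1}\leq2|\cdot|_j$, and the two norms agree if $\kappa\geq1/\ell_j$.

We start on $I_0$, where $W_\zeta=0$. The function $E=((v_k')^2+\kappa^2v_k^2)^{1/2}$ satisfies
\begin{align*}
E(r)\leq\kappa|v_k^0|+\int_0^r|V_0v_k-F_k|\,\de s,\qquad|v_k(r)|\leq|v_k^0|+\int_0^rE\,\de s.
\end{align*}
Gronwall's inequality on $[0,1]$ and direct integration on $[1,R]$ give $E\leq C(1+\kappa)|v_k^0|+CR\sup_{I_0}|F_k|$. For $\kappa\geq1$ we use $|v_k|\leq E/\kappa$, and for $\kappa\leq1$ we integrate once more. In both cases,
\begin{align}\label{e:inner}
|v_k|+|v_k'|/\tilde\kappa_1\leq CR|v_k^0|+CR^2\|F\|_YX_{k,0}\qquad\text{on }[0,R].
\end{align}
Applying this estimate to $v_k-v_k^0\psi_{\nu_k}$ proves~\eqref{e:rad2}.

Put $M=C_*R^2\varrho$, with a large constant $C_*$. We choose the coefficients $\zeta_{j,k}$ by induction on $j$ such that
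\begin{align}\label{e:induction}
|\xi(r_j)|_j\leq MX_{k,j}\qquad\text{for all }k\in\Osc.
\end{align}
For $j=1$ this holds by~\eqref{e:weights} and~\eqref{e:inner}. Suppose that $w$ has been chosen on $[0,r_j]$ and that~\eqref{e:induction} holds. By~\eqref{e:W}, equation~\eqref{e:linear} on $I_j$ is equivalent to
\begin{align*}
v_k'=wv_k+p,\qquad p'=-\kappa^2v_k-\Big(w+\frac{d-1}r\Big)p-F_k.
\end{align*}
In view of~\eqref{e:thin} and~\eqref{e:separation}, Lemma~\ref{l:averaging} applies to the homogeneous system for every choice of the $\zeta_{j,k}$, and $\sigma_j\geq1/\ell_j$. By the variation of constants formula, $F_k$ contributes to $|\xi|_j$ on $I_j$ at most
\begin{align}\label{e:source}
2\eu^8\ell_j^2\varrho Y_{k,j}\leq CR^2\eu^{2\sqrt j-j}\varrho X_{k,j}\leq\tfrac12\eu^{-8}MX_{k,j},
\end{align}
provided $C_*$ is large enough.

For $k\in\Osc_j$ we set
\begin{align}\label{e:feedback}
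\zeta_{j,k}=-\frac{A^2}{\max\{|A|,\eu^{-8}MX_{k,j}\}^2},\qquad A=v_k(r_j)+\frac{\iu\,p(r_j)}{\kappa}.
\end{align}
Here $\kappa\geq\sigma_j\geq1/\ell_j$, so that $|A|\leq MX_{k,j}$. The second assertion of Lemma~\ref{l:averaging}, together with~\eqref{e:source} and~\eqref{e:weights}, gives
\begin{align*}
|\xi(r_{j+1})|_{j+1}\leq\tfrac52\eu^{-8}MX_{k,j}\leq\eu^{-7}MX_{k,j}\leq MX_{k,j+1}.
\end{align*}
For $k\in\Osc\setminus\Osc_j$ we have $N_k>16(j+1)$, and hence $X_{k,j+1}=\eu^9X_{k,j}$. The first assertion of Lemma~\ref{l:averaging} and~\eqref{e:source} give
\begin{align*}
|\xi(r_{j+1})|_{j+1}\leq\max\{2\eu^8+1,\,2(\eu^2+1)\}MX_{k,j}\leq MX_{k,j+1},
\end{align*}
where the two entries correspond to $\kappa\geq1/\ell_j$ and $\kappa<1/\ell_j$. This closes the induction.

The same estimates show that $|v_k|\leq CMX_{k,j}$ throughout $I_j$, which is~\eqref{e:rad1}. Finally, the right-hand side of~\eqref{e:feedback} is continuous in $A$, and each shell involves finitely many coefficients. So continuity follows by induction on $j$.
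\end{proof}

The next lemma treats the harmonics below the threshold. For singular harmonics it solves~\eqref{e:linear} only up to a multiple of the corresponding bound state. In return, no small divisor appears in the estimate.

\begin{Lemma}\label{l:evanescent}
Let $R$ be large, $\omega$ admissible, $\zeta\in Z$ and $\|F\|_Y<\infty$. There exist functions $v_k$, $k\in\Ev\cup\Sing$, with
\begin{align}\label{e:ev}
|v_k(r)|\leq CR^{d+1}\|F\|_YX_k(r),\qquad r\geq0,
\end{align}
such that the following assertions hold.
\begin{itemize}
\item[1.] For $k\in\Ev$, the function $v_k$ is a regular solution of~\eqref{e:linear}.
\item[2.] For $k\in\Sing_i$, the function $v_k$ is a regular solution of
\begin{align}\label{e:defect}
(L_0+W_\zeta-\nu_k^2)v_k=F_k-\Pi_k\varphi_i,\qquad\Pi_k=\langle F_k-W_\zeta v_k,\varphi_i\rangle.
\end{align}
\end{itemize}
Both $v_k$ and $\Pi_k$ depend continuously on $(F,\zeta)$ on sets where $\|F\|_Y$ is bounded.
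\end{Lemma}
\begin{proof}
Let $k\in\Ev$. Put $\nu=\nu_k$ and $\mu=(m^2-\nu^2)^{1/2}$. By~\eqref{e:dioph}, we have $\mu\geq m-\nu\geq c|k|^{-\tau}$. By Lemma~\ref{l:potential}, we may assume $\frac12\leq h^2\leq2$. On $r\geq1$, the substitution $v_k=hy$ turns~\eqref{e:linear} into
\begin{align*}
-(\rho y')'+\mu^2\rho y=hr^{d-1}F_k,\qquad\rho=h^2r^{d-1}.
\end{align*}
Since $W_\zeta$ tends to $0$, the homogeneous equation has a one-dimensional space of bounded solutions, and these decay exponentially. An integration by parts shows that the nontrivial ones have no zeros. Let $y_+$ be the one with $y_+(1)=1$. By the Dirichlet principle,
\begin{align}\label{e:DtN}
D(r):=-\frac{\rho y_+'}{y_+}(r)=\min_{y(r)=1}\int_r^\infty\rho\big((y')^2+\mu^2y^2\big)\,\de s.
\end{align}
As $\rho(s)\geq\rho(r)/4$ for $s\geq r$, we get $D(r)\geq\mu\rho(r)/4$. Thus $y_+(s)\leq y_+(r)\eu^{-\mu(s-r)/4}$ for $s\geq r$. Let $y_-$ be a nontrivial homogeneous solution with $y_-(1)=0$. The Dirichlet principle on $[1,r]$ gives $D_-(r):=(\rho y_-'/y_-)(r)\geq1/(2r)$. Hence the Green's function for the Dirichlet condition at $r=1$, which is symmetric, satisfies
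\begin{align}\label{e:green}
0\leq G(r,s)=\frac1{D(r)+D_-(r)}\,\frac{y_+(s)}{y_+(r)}\leq2r\,\eu^{-\mu(s-r)/4},\qquad1<r\leq s.
\end{align}
The bounded solutions on $r\geq1$ are $y=y(1)y_++\int_1^\infty G(\cdot,s)hF_ks^{d-1}\de s$. Since $h=1$ near $r=1$, they are characterized by
\begin{align}\label{e:matching}
v_k'(1)+D(1)v_k(1)=\int_1^\infty y_+hF_ks^{d-1}\,\de s.
\end{align}

Let $D_0(\mu)$ be the value of $D(1)$ for $h\equiv1$. It equals $\mu K_{d/2}(\mu)/K_{d/2-1}(\mu)$, in terms of modified Bessel functions, and extends continuously to $\mu=0$ with value $\max\{d-2,0\}$. By (H1) and (H2), the continuous function $\nu\mapsto\psi_\nu'(1)+D_0(\mu)\psi_\nu(1)$ on $[0,m]$ vanishes only at $\Omega_1,\ldots,\Omega_n$. Moreover, \eqref{e:DtN} and Lemma~\ref{l:potential} yield $|D(1)-D_0(\mu)|\leq C/R$. Therefore,
\begin{align*}
|\psi_\nu'(1)+D(1)\psi_\nu(1)|\geq c
\end{align*}
for large $R$, uniformly in $k\in\Ev$. On $[0,1]$, a regular solution of~\eqref{e:linear} is the sum of $v_k(0)\psi_\nu$ and a fixed function whose $C^1$-norm is at most $C\sup_{[0,1]}|F_k|$. So~\eqref{e:matching} determines $v_k(0)$, and there is exactly one bounded regular solution. By~\eqref{e:green},~\eqref{e:matching} and~\eqref{e:shell1}, it obeys, for $r\in I_j$,
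\begin{align*}
|v_k(r)|&\leq C\|F\|_Y\sum_{j'\geq0}r_{j'+1}^{d+1}Y_{k,j'}\,\eu^{-\mu\dist(I_j,I_{j'})/4}\\
&\leq CR^{d+1}\|F\|_Y\,b_k\sum_{j'\geq0}\eu^{-j'/2}\exp\big(-\max\{N_k,7j'\}-\tfrac14\mu\dist(I_j,I_{j'})\big).
\end{align*}
We claim that the last exponential is at most $C\exp(-\max\{N_k,7j\})$. This is clear if $N_k\geq7j$ or if $j'\geq j-1$. In the remaining case, we have $\mu\geq cj^{-8\tau}$ and $\dist(I_j,I_{j'})\geq\ell_{j-1}\geq\eu^{\sqrt{j-1}}$, so that $\frac14\mu\dist(I_j,I_{j'})\geq7j-C$. This proves the claim, and hence~\eqref{e:ev} for $k\in\Ev$.

Now let $k\in\Sing_i$. Let $Q_i=1-\langle\cdot,\varphi_i\rangle\varphi_i$, and let $G_z=(L_0-z)^{-1}Q_i$ be the reduced resolvent on radial functions. Choose a contour that surrounds $[(\Omega_i-\delta)^2,(\Omega_i+\delta)^2]$ and leaves all spectrum of $L_0$ other than $\Omega_i^2$ in its exterior. For $z$ on the contour, the radial Green's function of $L_0-z$ decays exponentially away from the diagonal. Since $\varphi_i$ also decays exponentially, we have
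\begin{align}\label{e:reduced}
|(G_zv)(r)|\leq C\sup_{s\geq0}\eu^{-c|r-s|}|v(s)|.
\end{align}
As $G_z$ is holomorphic inside the contour, the maximum principle extends~\eqref{e:reduced} to $z=\nu_k^2$. By~\eqref{e:slow}, the operator $G_{\nu_k^2}$ is then bounded for the norm $\sup_r|v(r)|/X_k(r)$, uniformly in $k$ and large $R$. Since $\|W_\zeta\|_{L^\infty}\leq C/R$, the equation
\begin{align*}
v_k=G_{\nu_k^2}(F_k-W_\zeta v_k)
\end{align*}
has a unique solution of finite weighted norm, and $|v_k|\leq C\|F\|_YX_k$. Applying $L_0-\nu_k^2$ gives~\eqref{e:defect}.

To prove continuity, take a convergent sequence of data $(F,\zeta)$ with $\|F\|_Y$ bounded, and fix $k$. The corresponding functions $v_k$ satisfy~\eqref{e:ev}, and by the differential equation they are locally bounded in $C^1$. Every subsequential limit solves the limiting problem, which has only one solution obeying~\eqref{e:ev}. So $v_k$ converges locally uniformly, and $\Pi_k$ converges by dominated convergence.
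\end{proof}

It remains to make all defects $\Pi_k$ vanish. For this we use the initial values $v_k^0$, which Lemma~\ref{l:radiating} leaves free.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first choose an auxiliary standing wave and the frequency vector. Next, we determine which cubic interactions reach the singular harmonics. We then define a map whose fixed points solve~\eqref{e:torus}, and show that it preserves a convex set. Throughout, $\eps$ is small. Note that $R^{d+2}=\eps^{-1/4}$ and $R^2\leq\eps^{-1/6}$.

\paragraph*{The auxiliary harmonic.}
As $n\geq2$ and $\Omega$ is rationally independent, the set $\{k\cdot\Omega:k\in\Lambda\}$ is dense in $\R$. By (H4), we can fix $k_*\in\Lambda$ such that
\begin{align*}
|k_*|>5,\qquad\nu_*:=k_*\cdot\Omega>m,\qquad B_i(\nu_*,\nu_*+2\Omega_i)\neq0,\quad i=1,\ldots,n.
\end{align*}
We now fix $\delta$ so small that, in addition to the conditions in~\S\ref{sec:setup}, we have $\nu_*-\delta>m$ and
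\begin{align}
|q\cdot\Omega|&>4\delta&&\text{for }q\in\Z^n\text{ with }0<|q|\leq4|k_*|,\label{e:delta1}\\
|B_i(\nu,\nu')|&\geq c&&\text{for }|\nu-\nu_*|\leq\delta,\ |\nu'-\nu_*-2\Omega_i|\leq2\delta.\label{e:delta2}
\end{align}

\paragraph*{The frequency vector.}
Define $\omega^0=\Omega+O(\eps^2)$ by
\begin{align*}
(\omega_i^0)^2=\Omega_i^2+\lambda\eps^2a_i^{-1}\big\langle(\Phi^3)_{\eb_i},\varphi_i\big\rangle+6\lambda\eps^3B_i(\nu_*,\nu_*).
\end{align*}
Lemma~\ref{l:dioph} provides an admissible $\omega$ with $|\omega-\omega^0|\leq\eps^4$. This gives the first assertion. Set
\begin{align*}
\Theta=\eps\Phi+\eps^{3/2}\Psi,\qquad\Psi(\theta,r)=2\psi_{\nu_{k_*}}(r)\cos(k_*\cdot\theta).
\end{align*}
The Fourier support of $\Theta$ is $\mathcal A=\{\pm\eb_1,\ldots,\pm\eb_n,\pm k_*\}$. Since $|k_*|>5$, we have
\begin{align*}
(\Theta^3)_{\eb_i}=\eps^3(\Phi^3)_{\eb_i}+6\eps^4a_i\varphi_i\psi_{\nu_{k_*}}^2.
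\end{align*}
The choice of $\omega$ and the smoothness of $B_i$ then imply
\begin{align}\label{e:shift}
\eps a_i(\omega_i^2-\Omega_i^2)-\lambda\big\langle(\Theta^3)_{\eb_i},\varphi_i\big\rangle=O(\eps^5).
\end{align}

\paragraph*{Interactions with the singular harmonics.}
To each $k\in\Sing_i$ we assign the partner
\begin{align*}
k^\sharp=k+k_*+\eb_i\in\Lambda.
\end{align*}
Its frequency lies within $2\delta$ of $\nu_*+2\Omega_i$. So $k^\sharp\in\Osc$. By~\eqref{e:delta1}, the map $k\mapsto k^\sharp$ is injective on $\Sing$ and omits $k_*$. For real numbers $\beta_k$ with $|\beta_k|\leq X_{k,0}$, $k\in\Sing$, we put
\begin{align*}
z[\beta](\theta,r)=2\sum_{k\in\Sing}\beta_k\psi_{\nu_{k^\sharp}}(r)\cos(k^\sharp\cdot\theta).
\end{align*}
We claim that every $k\in\Sing_i$ satisfies
\begin{align}\label{e:selection}
(\Theta^3)_k=0\ \text{ unless }k=\eb_i,\qquad\big(\Theta^2z[\beta]\big)_k=2\eps^{5/2}a_i\,\varphi_i\,\psi_{\nu_{k_*}}\psi_{\nu_{k^\sharp}}\,\beta_k.
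\end{align}

If $k$ is a sum of three elements of $\mathcal A$, then $|(k-\eb_i)\cdot\Omega|\leq\delta+C\eps^2$. Hence $k=\eb_i$ by~\eqref{e:delta1}, which is the first identity. For the second, suppose that $k=s\,l^\sharp+q_1+q_2$ with $s\in\{\pm1\}$, $l\in\Sing_{i'}$ and $q_1,q_2\in\mathcal A$. Taking the scalar product with $\omega$, we see that
\begin{align*}
q=\eb_i-s(2\eb_{i'}+k_*)-q_1-q_2
\end{align*}
satisfies $|q\cdot\Omega|\leq2\delta+C\eps^2$. So $q=0$ by~\eqref{e:delta1}, that is,
\begin{align*}
\eb_i-2s\eb_{i'}=sk_*+q_1+q_2.
\end{align*}
Since $|k_*|>5$, the multiples of $k_*$ on the right must cancel. Thus one of $q_1,q_2$ equals $-sk_*$, and the other has length one and equals $\eb_i-2s\eb_{i'}$. This forces $s=1$, $i'=i$ and $\{q_1,q_2\}=\{-k_*,-\eb_i\}$. Then $l^\sharp=k^\sharp$, so $l=k$, and~\eqref{e:selection} follows.

\paragraph*{The fixed-point map.}
The function $U=\eps\Phi+v$ solves~\eqref{e:torus} with $W=W_\zeta$ if~\eqref{e:linear} holds for all $k\in\Lambda_+$, where
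\begin{align}\label{e:F}
F=F(v,\zeta)=-f(\eps\Phi+v)+2\eps\sum_{i=1}^na_i\big(\omega_i^2-\Omega_i^2-W_\zeta\big)\varphi_i\cos\theta_i.
\end{align}
Given $v$, we define $\beta_k=v_{k^\sharp}(0)$ for $k\in\Sing$. Let $\mathcal K$ be the set of all pairs $(v,\zeta)$ with $\zeta\in Z$ and
\begin{align}\label{e:K}
\|v\|_X\leq\eps^{5/4},\qquad|\beta_k|\leq\eps^2X_{k,0}\ \text{ for }k\in\Sing,\qquad\big\|v-\eps^{3/2}\Psi-z[\beta]\big\|_0\leq\eps^{11/4}.
\end{align}
This is a closed convex subset of a Fr\'echet space, namely a countable product of copies of $C([0,\infty))$ and $\C$. It is nonempty, because we may take for $v$ the function $\eps^{3/2}\Psi$, cut off within $I_1$.

Let $(v,\zeta)\in\mathcal K$. The exponential decay of $\varphi_i$ and~\eqref{e:shell1} give $\|\varphi_i\cos\theta_i\|_Y\leq C$ and $\|W_\zeta\Phi\|_Y\leq C\eu^{-cR}$. With Lemma~\ref{l:product}, we infer
\begin{align}\label{e:Fbound}
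\|F(v,\zeta)\|_Y\leq C\eps^3.
\end{align}
We define $\mathcal T(v,\zeta)=(\tilde v,\tilde\zeta)$ in three steps.
\begin{itemize}
\item[(a)] Lemma~\ref{l:evanescent}, applied to $(F,\zeta)$, yields $\tilde v_k$ for $k\in\Ev\cup\Sing$ and the defects $\Pi_k$ for $k\in\Sing$.
\item[(b)] For $k\in\Sing_i$ we set
\begin{align*}
\tilde\beta_k=\beta_k+\frac{\Pi_k}{\eps^{5/2}\Gamma_k},\qquad\Gamma_k=6\lambda a_iB_i(\nu_{k_*},\nu_{k^\sharp}).
\end{align*}
By~\eqref{e:delta2}, we have $|\Gamma_k|\geq c$.
\item[(c)] Lemma~\ref{l:radiating} yields $\tilde\zeta$ and $\tilde v_k$ for $k\in\Osc$. We apply it to $F$ and to the initial values
\begin{align*}
v^0_{k_*}=\eps^{3/2},\qquad v^0_{k^\sharp}=\tilde\beta_k\ \text{ for }k\in\Sing,
\end{align*}
all other initial values being zero. We take $\varrho=C_1\eps^{3/2}$, with a large fixed constant $C_1$.
\end{itemize}
Step (c) is justified by~\eqref{e:Fbound} and by the bound~\eqref{e:betanew}, which we prove next.

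\paragraph*{Invariance of $\mathcal K$.}
Write $\eps\Phi+v=\Theta+z+y$ with $z=z[\beta]$. By~\eqref{e:K}, we have $\|\Theta\|_0\leq C\eps$, $\|z\|_0\leq C\eps^2$ and $\|y\|_0\leq\eps^{11/4}$. Lemma~\ref{l:product} gives
\begin{align}\label{e:expansion}
\big\|f(\eps\Phi+v)-\lambda\Theta^3-3\lambda\Theta^2z\big\|_0\leq C\big(\eps^2\|y\|_0+\eps\|z\|_0^2+\eps^5\big)\leq C\eps^{19/4}.
\end{align}
Let $k\in\Sing_i$. The functions $F_k$, $W_\zeta\tilde v_k$, $(\Theta^3)_k$ and $(\Theta^2z)_k$ are all bounded by $C\eu^{Cr/R}X_{k,0}$, by~\eqref{e:slow},~\eqref{e:ev},~\eqref{e:selection} and~\eqref{e:Fbound}. So the region $r\geq R$ contributes $O(\eu^{-cR})X_{k,0}$ to their scalar products with $\varphi_i$. On $I_0$ we have $W_\zeta=0$ and can use~\eqref{e:expansion}. Inserting~\eqref{e:F} into~\eqref{e:defect} and using~\eqref{e:selection}, as well as~\eqref{e:shift} if $k=\eb_i$, we arrive at
\begin{align*}
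\big|\Pi_k+\eps^{5/2}\Gamma_k\beta_k\big|\leq C\eps^{19/4}X_{k,0}.
\end{align*}
By the definition of $\tilde\beta_k$, this means
\begin{align}\label{e:betanew}
|\tilde\beta_k|\leq C\eps^{9/4}X_{k,0}.
\end{align}
Since $\tilde v_{k^\sharp}(0)=\tilde\beta_k$, the function $\tilde v$ satisfies the second condition in~\eqref{e:K}. Next,~\eqref{e:rad1},~\eqref{e:rad2},~\eqref{e:ev} and~\eqref{e:Fbound} yield
\begin{align*}
\|\tilde v\|_X&\leq CR^2\eps^{3/2}+CR^{d+1}\eps^3\leq C\eps^{4/3},\\
\big\|\tilde v-\eps^{3/2}\Psi-z[\tilde\beta]\big\|_0&\leq CR^{d+1}\eps^3=CR^{-1}\eps^{11/4}.
\end{align*}
Hence $\mathcal T$ maps $\mathcal K$ into itself for small $\eps$.

\paragraph*{Application of the Schauder--Tychonoff theorem.}
Each Fourier coefficient of $f(\eps\Phi+v)$ is a series of finite products of coefficients of $\eps\Phi+v$. By Lemma~\ref{l:product} and its proof, this series converges uniformly on $\mathcal K$. Thus $F(v,\zeta)$ is continuous on $\mathcal K$, and Lemmas~\ref{l:radiating} and~\ref{l:evanescent} show that $\mathcal T$ is continuous. For fixed $k$, the differential equation bounds $\tilde v_k$ in $C^1$ on compact intervals, uniformly on $\mathcal K$. By the theorems of Arzel\`a--Ascoli and Tychonoff, $\mathcal T(\mathcal K)$ is relatively compact.

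A continuous self-map of a nonempty closed convex subset of a Fr\'echet space has a fixed point if its image is relatively compact. Let $(v,\zeta)$ be a fixed point of $\mathcal T$. Then $\tilde\beta=\beta$, so all defects $\Pi_k$ vanish. Since also $\tilde\zeta=\zeta$, equation~\eqref{e:linear} holds for every $k\in\Lambda_+$, with one and the same potential $W=W_\zeta$. Therefore, $U=\eps\Phi+v$ solves~\eqref{e:torus} in the sense of distributions.

The second assertion is Lemma~\ref{l:potential}. The third follows from $|v_k(r)|\leq\eps^{5/4}b_k\eu^{-7j(r)}$ and~\eqref{e:shell2}. By Cauchy's estimates, all $\theta$-derivatives of $U$ decay faster than any power of $r$. Now read~\eqref{e:torus} and its $\theta$-derivatives as equations for $\Delta\partial_\theta^\alpha U$. All derivatives of $V_0+W$ are bounded. So interior elliptic estimates on unit balls show, by induction, that $U$ is smooth and that all its derivatives decay rapidly. Finally,~\eqref{e:Ubound} implies that $\langle U,\varphi_i\rangle/(2\eps a_i)$ tends to $\cos\theta_i$ in $C^2(\T^n)$ as $\eps\to0$. Hence a linear image of the map $\theta\mapsto(U,\omega\cdot\partial_\theta U)$ is $C^1$-close to the embedding $\theta\mapsto(\cos\theta_i,-\Omega_i\sin\theta_i)_{i=1}^n$. This proves the fourth assertion.
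\end{proof}

\section{Necessity of the logarithmic factor}\label{sec:sharp}

We have not optimized the power of the logarithm in~\eqref{e:Wbound}. However, under the Fermi golden rule of~\cite{SW}, the factor cannot be removed from Theorem~\ref{t:main}.

\begin{Proposition}\label{p:sharp}
Assume {\upshape(H1)}. Suppose that $3\Omega_i>m$ and $\langle\varphi_i^3,\psi_{3\Omega_i}\rangle\neq0$ for some $i$. Let $A>0$, let $\eps>0$ be sufficiently small, and put $R=\eps^{-1/(4d+8)}$. Let $|\omega-\Omega|\leq A\eps^2$, and let $W$ be a continuous radial function that vanishes for $r\leq R$ and satisfies $|W(r)|\leq A/r$. Then~\eqref{e:torus} has no classical solution, radial in $x$, that obeys~\eqref{e:Ubound} on $\T^n$ with $C=A$.
\end{Proposition}
\begin{proof}
Suppose that $U$ is such a solution. Constants may now depend on $A$. Put $\kappa=(9\omega_i^2-m^2)^{1/2}$, and let $\chi$ be the regular solution of $(L_0+W-9\omega_i^2)\chi=0$ with $\chi(0)=1$. Then $\chi=\psi_{3\omega_i}$ on $[0,R]$. For $r\geq R$, the function $E=((\chi')^2+\kappa^2\chi^2)^{1/2}$ satisfies $E'\leq AE/(\kappa r)$. Hence $E(r)\leq C(r/R)^{A/\kappa}$.

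The Fourier coefficient $U_{3\eb_i}$ decays faster than any power of $r$, and by~\eqref{e:torus} so does its derivative. Green's identity therefore gives $\langle f(U)_{3\eb_i},\chi\rangle=0$. On the other hand,~\eqref{e:Ubound} implies
\begin{align*}
\big|f(U)_{3\eb_i}-\lambda\eps^3a_i^3\varphi_i^3\big|\leq C\eps^{13/4}\eu^{-cr}+C\eps^{15/4}\exp\big(-\log_+^2(r/R)\big).
\end{align*}
The integral of the right-hand side against $|\chi|$ is at most $C\eps^{13/4}+C\eps^{15/4}R^d=o(\eps^3)$. Consequently, $0=\lambda\eps^3a_i^3\langle\varphi_i^3,\psi_{3\Omega_i}\rangle+o(\eps^3)$, which is false for small $\eps$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Trapping potentials with a generic mass}

Hypothesis (H2) does not involve $m$. We show that (H3) and (H4) exclude only a null set of masses. Together with Theorem~\ref{t:main} and the scaling~\eqref{e:scaling}, this proves Theorem~\ref{t:informal}.

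\begin{Proposition}\label{p:generic}
Suppose that, on radial functions, $-\Delta+V_0$ has exactly $n\geq2$ negative eigenvalues $-\mu_1^2<\ldots<-\mu_n^2$. Then {\upshape(H1)}, {\upshape(H3)} and {\upshape(H4)} hold for almost every $m>\mu_1$.
\end{Proposition}
\begin{proof}
For $m>\mu_1$, hypothesis (H1) holds with $\Omega_i=(m^2-\mu_i^2)^{1/2}$.

For (H3) we use the following consequence of a theorem of Kleinbock and Margulis~\cite[Theorem~A]{KM}. Let $\mathbf g=(g_1,\ldots,g_n)$ be real analytic on an open interval, with $1,g_1,\ldots,g_n$ linearly independent over $\R$. Then, for almost every $t$, the inequality $|k\cdot\mathbf g(t)+l|\leq|k|^{-n-1}$ has only finitely many solutions $(k,l)\in(\Z^n\setminus\{0\})\times\Z$. We apply this to $g_i(m)=\Omega_i/m=(1-\mu_i^2/m^2)^{1/2}$. Linear independence follows by expanding in powers of $m^{-2}$, since the $\mu_i^2$ are distinct and nonzero. For a non-exceptional $m$, none of the numbers $k\cdot\mathbf g(m)+l$ with $k\neq0$ vanishes, as otherwise all multiples of $(k,l)$ would be solutions. So (H3) holds with $\tau_0=n+1$.

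For (H4), let $\hat\psi_\kappa$ be the regular solution of $(-\Delta+V_0)\psi=\kappa^2\psi$ with $\psi(0)=1$. The function $\kappa\mapsto\langle\varphi_i^2,\hat\psi_1\hat\psi_\kappa\rangle$ does not depend on $m$. It is real analytic on $(0,\infty)$ and positive at $\kappa=1$, so it has at most countably many zeros. For $\nu=(m^2+1)^{1/2}$, the number $B_i(\nu,\nu+2\Omega_i)$ is the value of this function at
\begin{align*}
\kappa=\big(1+4\nu\Omega_i+4\Omega_i^2\big)^{1/2}.
\end{align*}
This expression is strictly increasing in $m$. Hence (H4) fails for at most countably many $m$.
\end{proof}

\subsection{The cubic and sine-Gordon equations}

Finally, we prescribe the mass and the nonlinearity and vary only the potential. The next result applies in particular to $f(u)=\pm u^3$ and $f(u)=m^2(\sin u-u)$.

\begin{Corollary}\label{c:dense}
Let $d\geq1$, $m>0$ and $n\geq2$. Let $V_*\in C(\R^d)$ be radial and tend to $0$ at infinity, and assume $-\Delta+V_*+m^2\geq c>0$. Then every $L^\infty$-neighborhood of $V_*$ contains a smooth radial potential $V$ with the following properties.
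\begin{itemize}
\item[1.] For some $N\in\N$, we have $V(x)=O\big(|x|^{-1}\log^N|x|\big)$ as $|x|\to\infty$.
\item[2.] Equation~\eqref{e:KG} has a real quasi-periodic solution of Schwartz class in $x$, whose orbit is dense in a torus of dimension at least $n$.
\end{itemize}
If $V_*=0$, then the dimension can be taken to be exactly $n$.
\end{Corollary}
\begin{proof}
Let $V_1,\chi\in C_c^\infty(\R^d)$ be radial, with $0\leq\chi\leq1$ and $\chi\neq0$. Consider $V_0=V_1-t\chi$ for $t\geq0$. By Sturm oscillation theory, the threshold is regular for all $t$ outside a discrete set. The number of negative radial eigenvalues increases by one across each point of this set, and tends to infinity with $t$.

For general $V_*$, take $V_1$ uniformly close to $V_*$, take $t>0$ small, and let $\chi=1$ on a sufficiently large ball. By the min-max principle, $-\Delta+V_0$ has at least $n$ negative radial eigenvalues, all larger than $-m^2$. After a slight increase of $t$, the threshold is regular. By Proposition~\ref{p:generic} and~\eqref{e:scaling}, the potential $s^2V_0(s\,\cdot)$ with mass $m$ satisfies, up to scaling, (H1)--(H4) for almost every $s$ near $1$. Now apply Theorem~\ref{t:main} with $s$ close to $1$ and $\eps$ small.

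For $V_*=0$, take $V_1=0$, and choose $t$ such that the threshold is regular and there are exactly $n$ negative radial eigenvalues. The same argument then applies for almost every small $s>0$, and $s^2V_0(s\,\cdot)$ tends to $0$ uniformly as $s\to0$.
\end{proof}

\appendix

\section{Averaging on a single shell}\label{app:averaging}

The following lemma is a quantitative form of the resonance mechanism in~\cite{Naboko,Simon,vNW}. What matters for us is that its first assertion holds uniformly for all $\kappa>0$. Recall that $g\in C_c^\infty((0,1))$ satisfies $g\geq0$ and $\int g=8$.

\begin{Lemma}\label{l:averaging}
There is $\eta_0\in(0,1)$, depending only on $g$, with the following property. Let $\ell,\sigma>0$ and $J\in\N_0$. Let $\kappa_1,\ldots,\kappa_J\geq\sigma$ have mutual distances at least $\sigma$, let $|\zeta_1|,\ldots,|\zeta_J|\leq1$, and let $\vartheta\in C([0,\ell],\R)$. Assume
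\begin{align*}
\frac{(1+J)^2}{\sigma\ell}\leq\eta_0,\qquad\|\vartheta\|_{L^1}\leq\eta_0.
\end{align*}
For $\kappa>0$, let $T(s,s')$ be the evolution of the system
\begin{align*}
v'=wv+p,\qquad p'=-\kappa^2v-(w+\vartheta)p,\qquad w(s)=\frac2\ell g\Big(\frac s\ell\Big)\sum_{l=1}^J\Re\big(\zeta_l\eu^{-2\iu\kappa_ls}\big).
\end{align*}
Equip $\R^2$ with the norm $(v^2+p^2/\tilde\kappa^2)^{1/2}$, where $\tilde\kappa=\max\{\kappa,1/\ell\}$.
\begin{itemize}
\item[1.] For $0\leq s'\leq s\leq\ell$ we have $\|T(s,s')\|\leq2\eu^8$. If $\kappa<1/\ell$, then $\|T(s,s')\|\leq\eu^2$.
\item[2.] Let $\kappa=\kappa_l$, $(v,p)\in\R^2$, $A=v+\iu p/\kappa$ and $A_0>0$. If $\zeta_l=-A^2/\max\{|A|,A_0\}^2$, then
\begin{align*}
|T(\ell,0)(v,p)|\leq\max\{A_0,\eu^{-8}|A|\}+\eu^{-8}|A|.
\end{align*}
\end{itemize}
\end{Lemma}
\begin{proof}
In this proof, constants depend only on $g$. First let $\kappa<1/\ell$. Integration by parts shows that $H=\exp\int_0^sw$ satisfies $|\log H|\leq C\eta_0$. The variables $y_1=v/H$ and $y_2=\ell Hp$ solve
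\begin{align*}
y_1'=\ell^{-1}H^{-2}y_2,\qquad y_2'=-\kappa^2\ell H^2y_1-\vartheta y_2.
\end{align*}
By Gronwall's inequality, $\|T(s,s')\|\leq\eu^{1+C\eta_0}\leq\eu^2$ for small $\eta_0$.

Now let $\kappa\geq1/\ell$, which includes the case $\kappa=\kappa_l$. The complex amplitude $y=\eu^{\iu\kappa s}(v+\iu p/\kappa)$ solves
\begin{align*}
y'=q\bar y+Py,\qquad q(s)=\frac1\ell g\Big(\frac s\ell\Big)\sum_{l=1}^J\Big(\zeta_l\eu^{2\iu(\kappa-\kappa_l)s}+\bar\zeta_l\eu^{2\iu(\kappa+\kappa_l)s}\Big),
\end{align*}
where $P(s)$ is real linear with $\|P\|\leq|\vartheta|$. At most one $l$ satisfies $|\kappa-\kappa_l|<\sigma/2$. If there is one, let $q_0=\ell^{-1}g(s/\ell)\zeta_l\eu^{2\iu(\kappa-\kappa_l)s}$. Otherwise let $q_0=0$. All other terms of $q$ oscillate with frequency at least $\sigma$. So $Q(s)=\int_0^s(q-q_0)$ satisfies $|Q|\leq CJ/(\sigma\ell)$. The new variable $\tilde y=y-Q\bar y$ solves
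\begin{align*}
\tilde y'=q_0\bar{\tilde y}+\big(q_0\bar Q-Q\bar q\big)y+Py-Q\overline{Py}.
\end{align*}
Since $\|q\|_{L^1}\leq16J$, the terms after the first form a real linear function of $\tilde y$ whose coefficient has $L^1$-norm at most $C\eta_0$. The evolution $T_0$ of $\tilde y'=q_0\bar{\tilde y}$ has norm at most $\eu^8$, because $\|q_0\|_{L^1}\leq8$. By Gronwall's inequality, the evolution of $y$ differs from $T_0$ by at most $C\eta_0$ in norm. We choose $\eta_0$ so that $C\eta_0\leq\eu^{-8}$. This proves the first assertion.

For the second, we may assume $A\neq0$. Then $q_0=-t\,\ell^{-1}g(s/\ell)A^2/|A|^2$, with $t=|A|^2/\max\{|A|,A_0\}^2$. It follows that $T_0(\ell,0)A=\eu^{-8t}A$. This has modulus $\eu^{-8}|A|$ if $|A|\geq A_0$, and modulus at most $A_0$ otherwise. Adding the error $\eu^{-8}|A|$ completes the proof.
\end{proof}

\section{Diophantine frequencies}\label{app:diophantine}

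We need admissible vectors in very small balls near $\Omega$, with Diophantine constants that do not depend on the radius.

\begin{Lemma}\label{l:dioph}
Assume {\upshape(H3)} and let $A>0$. If $\eps>0$ is sufficiently small and $|\omega^0-\Omega|\leq A\eps^2$, then the ball of radius $\eps^4$ about $\omega^0$ contains an admissible vector.
\end{Lemma}
\begin{proof}
Put $K=\eps^{-1/(\tau_0+1)}$. For $\omega$ in the ball and $0<|k|\leq K$, we have $|k\cdot(\omega-\Omega)|\leq C\eps^2|k|\leq C\eps|k|^{-\tau_0}$. So~\eqref{e:dioph} holds for these $k$ by (H3). For $|k|>K$, condition~\eqref{e:dioph} fails only on three slabs of width at most $C|k|^{-\tau}$. Together, these slabs cover a fraction of the ball that is at most
\begin{align*}
C\eps^{-4}\sum_{|k|>K}|k|^{-\tau}\leq C\eps^{-4}K^{n-\tau}=C\eps.
\end{align*}
This is less than $1$ for small $\eps$.
\end{proof}

\end{document}
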